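\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bd}{\partial}
\newcommand{\rno}{\mathbb{R}^{n+1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Optimal regularity of the Gauss curvature flow in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed convex hypersurface of class $C^{1,1}$ in $\rno$, $n\geq 3$, stays of class $C^{1,\frac1{n-1}}$ under the Gauss curvature flow until it vanishes. No strict convexity or non-degeneracy is assumed, and the exponent is optimal for every such hypersurface with a flat side. The result is local in the initial data: the flow of an arbitrary convex body has this regularity away from the set where the initial hypersurface fails to be $C^{1,1}$. This is the higher dimensional counterpart of the $C^{1,1}$ estimate of Andrews for surfaces.
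\end{abstract}

\maketitle

\section{Introduction}

A family of closed convex hypersurfaces $\Sigma_t=F(\mathbb S^n,t)\subset\rno$ moves by the Gauss curvature flow if
\begin{equation}\label{eq:GCF}
\bd_tF=-K\,\nu,
\end{equation}
where $K$ is the Gauss curvature and $\nu$ is the outer unit normal. The boundary $\Sigma_0$ of any convex body $E_0$ generates a unique viscosity solution $\Sigma_t=\bd E_t$, $0\le t<T$, and $E_t$ shrinks to a point as $t\to T$ \cite[Theorem 15]{A00}. The equation degenerates where a principal curvature vanishes, so that a smooth, weakly convex hypersurface can lose regularity as it evolves. In this paper we determine how much is lost.

For surfaces the answer was given by Andrews \cite{A99}.

\begin{theorem}[Andrews]\label{thm:Andrews}
If $n=2$, then $\Sigma_t$ is of class $C^{1,1}$ for all $t\in(0,T)$.
\end{theorem}

For $n\geq3$ this fails. Rotationally symmetric solutions with a moving flat side are no better than $C^{1,\frac1{n-1}}$, see \cite[Section 1]{DS}. Our main result says that the flow never creates anything worse out of $C^{1,1}$ data.

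\begin{theorem}[Optimal regularity]\label{thm:main}
Let $n\geq3$, let $E_0\subset\rno$ be a convex body, and let $\Sigma_t$, $0\le t<T$, be the Gauss curvature flow of its boundary. Fix $T'<T$.
\begin{enumerate}
\item If $\Sigma_0$ is of class $C^{1,1}$, then every $\Sigma_t$ is of class $C^{1,\frac1{n-1}}$, and there is a constant $C=C(E_0,T')$ such that
\[
|\nu(X)-\nu(X')|^{n-1}\le C\,|X-X'|\qquad\text{for } X,X'\in\Sigma_t,\ 0\le t\le T'.
\]
\item In general, let $\cS\subset\Sigma_0$ be the closed set of points near which $\Sigma_0$ is not of class $C^{1,1}$. Then $\Sigma_t\setminus\cS$ is of class $C^{1,\frac1{n-1}}_{\rm loc}$. For each compact set $Z\subset\rno\setminus\cS$ there is a constant $C=C(E_0,T',Z)$ such that
\[
|\nu(X)-\nu(X')|^{n-1}\le \frac Ct\,|X-X'|\qquad\text{for } X,X'\in\Sigma_t\cap Z,\ 0<t\le T'.
\]
\end{enumerate}
\end{theorem}

Nothing is assumed about the set where the curvature of $\Sigma_0$ degenerates. It may contain flat faces of any dimension, cylindrical pieces, and points which are flat to infinite order. The estimate also holds across the times at which such pieces start to move or disappear. For a polytope, part (2) applies everywhere except on what remains of the faces of dimension less than $n$. The set $\cS$ has to be removed in general, because the edges of a cube persist for a while when $n\geq4$ \cite[Section 4]{DS}.

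The exponent cannot be improved, even if $\Sigma_0$ is smooth. In fact, every flat side realizes it.

\begin{theorem}[Flat sides]\label{thm:flat}
Let $n\geq3$, let $\Sigma_0$ be of class $C^{1,1}$, and let $\Pi$ be a supporting hyperplane of $E_0$. Then the area $\cA(t)=\mathcal H^n(E_t\cap\Pi)$ is locally Lipschitz on $[0,T)$. If $\cA(t_2)<\cA(t_1)$, then for a set of times $t\in[t_1,t_2]$ of positive measure, $\Sigma_t$ is not of class $C^{1,\gamma}$ for any $\gamma>\frac1{n-1}$. Such $t_1,t_2$ exist whenever $\cA(0)>0$.
\end{theorem}

\medskip

Firey \cite{F} proposed \eqref{eq:GCF} as a model for the wearing of stones. Smooth strictly convex solutions are well understood. Tso \cite{T} showed that they stay smooth and shrink to points. These points are round, by Andrews \cite{A99} for $n=2$, and by Guan--Ni \cite{GN} together with Brendle--Choi--Daskalopoulos \cite{BCD} for all $n$.

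The study of weakly convex solutions began with Hamilton's observation \cite{H} that flat sides persist. Waiting times were found by Chopp--Evans--Ishii \cite{CEI}. For $n=2$, the smoothness of the boundary of a non-degenerate flat side was proved by Daskalopoulos--Hamilton \cite{DH} and Daskalopoulos--Lee \cite{DL}, and these solutions show that Theorem \ref{thm:Andrews} is optimal. Choi--Daskalopoulos--Lee \cite{CDL} obtained the optimal $C^{1,1}$ estimate for translators in $\mathbb R^3$ and used it to produce flat sides on them. They pointed to the lower regularity as the obstacle in higher dimensions, and that discussion is the starting point of the present work.

For $n\geq3$ two earlier results are closest to Theorem \ref{thm:main}. Daskalopoulos--Savin \cite{DS} proved that solutions with $C^{1,\gamma_0}$ initial data are of class $C^{1,\gamma}$ for some $\gamma>0$. Their method allows measurable coefficients and does not identify the exponent. Huang--Wang--Zhou \cite{HWZ1,HWZ2} found the precise behavior near a flat side before it vanishes. They assume that $\Sigma_0$ is smooth and strictly convex away from the flat side, that the interface is uniformly convex, and that $\Sigma_0$ already has the non-degenerate $C^{1,\frac1{n-1}}$ profile there.

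\smallskip

\noindent{\em Discussion of the proof:}

\smallskip

Let $\lambda_1\geq\dots\geq\lambda_n$ be the principal curvatures. Near a moving flat side, at a point where the normal has turned by a small angle $s$, one has $\lambda_1\approx s^{2-n}$ and $\lambda_2,\dots,\lambda_n,K\approx s$. We do not estimate the unbounded quantity $\lambda_1$ directly. Instead we bound from below the geometric mean of the other curvatures,
\[
R=(\lambda_2\cdots\lambda_n)^{\frac1{n-1}}.
\]
Let $N(X)$ be the normal of $\Sigma_0$ at the point nearest to $X$. Up to an approximation error, we prove
\begin{equation}\label{eq:two}
K\le \frac Ct\,\lambda_n\qquad\text{and}\qquad R\geq c\,|\nu-N|.
\end{equation}
Since $\lambda_1=K/R^{n-1}$ and $\lambda_n\le R$, these give $|\nu-N|^{n-2}\lambda_1\le C/t$. Thus $|\nu-N|^{n-2}(\nu-N)$ is Lipschitz on $\Sigma_t$, and Theorem \ref{thm:main} follows.

The first estimate in \eqref{eq:two} holds for all initial data. For $n=2$ it is Theorem \ref{thm:Andrews}, and, as in \cite{A99,CDL}, its proof uses a weight depending on $|F|^2$.

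The second estimate is the main point. For $n\geq3$ the function $R$ is a supersolution of a linear parabolic equation, but it may vanish at $t=0$, so its positivity has to be generated by the flow. Two facts do this. Where $\Sigma_t$ bends much more sharply than $\Sigma_0$, it must have moved, and therefore $K\geq cs^2$. If in addition $R\ll s$, then the mean curvature $H\geq K/R^{n-1}$ is very large. Hence a barrier for $R$ needs to be a subsolution only where $H$ is large. Apart from constants and a cut-off, our barrier is
\[
s+\frac{s^2}{\sqrt{tK}}-\sqrt w,
\]
where $w$ is the depth below a supporting hyperplane of $E_0$, and $s$ is the distance from $\nu$ to the normal of that hyperplane.

\smallskip

\noindent{\em Outline of the paper:}

\smallskip

Section 2 contains the notation and the evolution equations. The two estimates in \eqref{eq:two} are proved in Sections 3 and 4. In Section 5 we pass to viscosity solutions and prove Theorems \ref{thm:main} and \ref{thm:flat}.

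\begin{remark}
We treat closed hypersurfaces and the speed $K$ only. We make no claim about other powers of $K$, or about initial data which are merely of class $C^{1,\frac1{n-1}}$.
\end{remark}

\section{Notation}

Throughout the paper $E_0$ and $T'<T$ are fixed. We choose a point $O$ and radii $r,D$ with $B_{3r}(O)\subset E_{T'}$ and $E_0\subset B_D(O)$.

\begin{definition}[Approximations]\label{def:approx}
Let $\delta>0$. A \emph{$\delta$-approximation} is a smooth solution $\tilde\Sigma_t=\bd\tilde E_t$ of \eqref{eq:GCF} on $[0,T']$, with positive principal curvatures, such that
\[
\tilde E_0\subset E_0\subset\tilde E_0+\overline B_\delta,\qquad B_{2r}(O)\subset\tilde E_{T'}.
\]
\end{definition}

If smooth bodies with positive curvature increase to $E_0$, then their flows converge to $E_t$ in the Hausdorff distance for each $t<T$. This is how the viscosity solution is constructed; see \cite[Section 8]{A00} or \cite[Section 2]{CCD}. These flows are eventually $\delta$-approximations, with $\delta\to0$.

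In Sections 2--4 all geometric quantities refer to a $\delta$-approximation. The positive constants $c,C$ never depend on $\delta$ or on the approximation.

\begin{notation}\label{not:basic}
We use the following quantities.
\begin{enumerate}
\item $h_{ij}$ is the second fundamental form and $b^{ij}$ is its inverse. We compute in an orthonormal frame with $h_{ij}=\lambda_i\delta_{ij}$ and $\lambda_1\geq\dots\geq\lambda_n>0$ at the point in question.
\item We set
\[
H=\sum_i\lambda_i,\qquad \beta=\sum_i\frac1{\lambda_i},\qquad \sigma=K\beta,\qquad R=\Big(\frac K{\lambda_1}\Big)^{\frac1{n-1}},\qquad k=(n+1)\,tK .
\]
Thus $\sigma$ is the $(n-1)$-th elementary symmetric function of the principal curvatures.
\item $h_{ijl}=\nabla_lh_{ij}$ is totally symmetric. We write $a_{il}=h_{iil}/\lambda_i$ and $\kappa_l=\nabla_l\log K=\sum_ia_{il}$.
\item We use the operator and the inner product
\[
\cL=b^{ij}\nabla_i\nabla_j-\frac1K\,\bd_t,\qquad \la\nabla f,\nabla g\ra_b=b^{ij}\nabla_if\,\nabla_jg .
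\]
If $f$ has a local maximum at $(p_1,t_1)$ among the times $t\le t_1$, and $t_1>0$, then $\cL f\le0$ there.
\item $u_0(e)=\max_{Y\in E_0}\la Y,e\ra$ is the support function of $E_0$.
\end{enumerate}
\end{notation}

\begin{lemma}[Evolution equations]\label{lem:evol}
For every fixed $Y\in\rno$,
\begin{gather}
\cL F=-(n-1)\nu,\qquad \cL\nu=-H\nu,\qquad \cL K=-HK,\qquad \cL k=-Hk-(n+1),\label{eq:ev1}\\
\cL\la F-Y,\nu\ra=n+1-H\la F-Y,\nu\ra,\label{eq:ev2}\\
\cL|F-Y|^2=2\beta-2(n-1)\la F-Y,\nu\ra .\label{eq:ev3}
\end{gather}
Moreover, for each fixed index $i$,
\begin{equation}\label{eq:ev4}
\cL h^i_i=\sum_{j,l}\frac{h_{ijl}^2}{\lambda_j\lambda_l}-\kappa_i^2-H\lambda_i+(n-1)\lambda_i^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use the standard identities
\[
\nabla_i\nabla_jF=-h_{ij}\nu,\quad \nabla_i\nu=h_i^j\nabla_jF,\quad \bd_t\nu=\nabla K,\quad \bd_th^i_j=\nabla^i\nabla_jK+Kh^i_lh^l_j .
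\]
Together with the Codazzi equations they give \eqref{eq:ev1}, and the product rule then gives \eqref{eq:ev2} and \eqref{eq:ev3}. For \eqref{eq:ev4} we combine the last identity with
\[
\frac{\nabla_i\nabla_iK}K=b^{jl}\nabla_i\nabla_ih_{jl}-\sum_{j,l}\frac{h_{ijl}^2}{\lambda_j\lambda_l}+\kappa_i^2
\]
and the commutation formula $b^{jl}\nabla_i\nabla_ih_{jl}=b^{jl}\nabla_j\nabla_lh_{ii}+H\lambda_i-n\lambda_i^2$.
\end{proof}

\section{Curvature bound}

In this section we show that $t\sigma$ is bounded. No regularity of $\Sigma_0$ is needed, and the constants depend only on $n,r,D,T'$. We start with two known speed bounds. The first is due to Tso \cite{T}, and the second is an integrated form of Chow's Harnack inequality \cite{Ch}.

\begin{lemma}[Speed bounds]\label{lem:speed}
We have $K\le Ct^{-\frac n{n+1}}$ and $K\le C(1+\max K(\cdot,0))$. Moreover,
\begin{equation}\label{eq:lower}
k+\delta\geq u_0(\nu)-\la F,\nu\ra .
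\end{equation}
\end{lemma}

\begin{proof}
Let $u=\la F-O,\nu\ra\in[2r,D]$ and $W=K/(u-r)$. At a spatial maximum of $W$, Lemma \ref{lem:evol} and $H\geq nK^{1/n}$ give
\[
\bd_tW\le W^2(n+1-rH)\le W^2\big(n+1-nr^{1+\frac1n}W^{\frac1n}\big).
\]
The upper bounds follow by comparison with the ordinary differential equation.

For $Y\in\tilde E_0$, the function $J=k+\la F-Y,\nu\ra$ satisfies $\cL J=-HJ$ and is nonnegative at $t=0$. Hence it stays nonnegative. Maximizing $\la Y,\nu\ra$ over $Y\in\tilde E_0$ and using $E_0\subset\tilde E_0+\overline B_\delta$, we obtain \eqref{eq:lower}.
\end{proof}

\begin{lemma}\label{lem:sigma}
The function $\sigma$ satisfies
\[
\cL\log\sigma\geq-n\beta\,|\nabla\log\sigma|^2-\frac{n^2}\beta .
\]
\end{lemma}

\begin{proof}
Differentiating $\beta=b^i_i$ twice and using \eqref{eq:ev4}, we find
\begin{align*}
\cL\beta&=-\sum_i\frac{\cL h^i_i}{\lambda_i^2}+2\sum_{i,j,l}\frac{h_{ijl}^2}{\lambda_i^2\lambda_j\lambda_l}\\
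&=\sum_{i,j,l}\frac{h_{ijl}^2}{\lambda_i^2\lambda_j\lambda_l}+\sum_l\frac{\kappa_l^2}{\lambda_l^2}+H\beta-n(n-1).
\end{align*}
Also $\cL\log K=-H-\sum_l\kappa_l^2/\lambda_l$. Put $\theta_i=1/(\beta\lambda_i)$, so that $\sum_i\theta_i=1$ and $\nabla_l\log\beta=-\sum_i\theta_ia_{il}$. Dropping the terms in which $i,j,l$ are all different, we get
\begin{equation}\label{eq:Il}
\cL\log\sigma\geq\sum_l\frac{I_l}{\lambda_l}-\frac{n^2}\beta,
\end{equation}
where
\[
I_l=\sum_i\theta_ia_{il}^2-\Big(\sum_i\theta_ia_{il}\Big)^2+\sum_{i\neq l}(\theta_i+\theta_l)a_{il}^2-(1-\theta_l)\kappa_l^2 .
\]

Fix $l$. We abbreviate $a_i=a_{il}$, $\theta=\theta_l$, $z=\nabla_l\log\sigma$, and set
\[
A=\sum_{i\neq l}a_i,\qquad \bar a=\frac1{1-\theta}\sum_{i\neq l}\theta_ia_i,\qquad y=a_l-\bar a .
\]
Then $\sum_i\theta_ia_i=\bar a+\theta y$, so $\kappa_l=\bar a+\theta y+z$. Comparing with $\kappa_l=a_l+A$ gives $(1-\theta)y=z-A$. Using the inequality $\sum_{i\neq l}\theta_ia_i^2\geq(1-\theta)\bar a^2$ twice, we obtain
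\begin{align*}
I_l&\geq\theta(1-\theta)y^2+(1-\theta)\bar a^2+\theta\sum_{i\neq l}a_i^2-(1-\theta)(\bar a+\theta y+z)^2\\
&=\theta\Big(A^2+2\bar aA+\sum_{i\neq l}a_i^2\Big)-2\bar az-z^2 .
\end{align*}
The last expression is affine in $\bar a$, and $\bar a$ is a convex combination of the $a_j$ with $j\neq l$. Hence for some $j\neq l$,
\[
I_l\geq\theta\Big((A+a_j)^2+\sum_{i\neq j,l}a_i^2\Big)-2a_jz-z^2 .
\]
Since $(A+a_j)-\sum_{i\neq j,l}a_i=2a_j$, the Cauchy--Schwarz inequality bounds the bracket from below by $4a_j^2/(n-1)$. Therefore
\[
I_l\geq-\frac{n-1}{4\theta}z^2-z^2\geq-\frac n\theta\,z^2 .
\]
As $1/(\lambda_l\theta_l)=\beta$, the lemma follows from \eqref{eq:Il}.
\end{proof}

\begin{theorem}[Curvature bound]\label{thm:sigma}
We have $t\sigma\le C$. If $\lambda_1\le\Lambda_0$ at $t=0$, then $\sigma\le C$, where $C$ now depends also on $\Lambda_0$.
\end{theorem}

\begin{proof}
Let $\tau=0$ in the first case and $\tau=1$ in the second. By Lemma \ref{lem:speed}, $(t+\tau)(K+K^{1+\frac1n})\le C$ in both cases. Consider
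\[
f=\log\big((t+\tau)\sigma\big)+\mu|F-O|^2,\qquad \mu=\frac1{4nD^2}.
\]
If $f$ attains its maximum at $t=0$, then $\tau=1$ and we are done. Otherwise, at the maximum point we have $|\nabla\log\sigma|\le2\mu D$. Lemma \ref{lem:sigma} and \eqref{eq:ev3} give
\[
0\geq\cL f\geq(2\mu-4n\mu^2D^2)\beta-\frac{n^2}\beta-2n\mu D-\frac1{(t+\tau)K}.
\]
The coefficient of $\beta$ equals $\mu$. We multiply by $(t+\tau)K$ and use $\beta\geq nK^{-1/n}$ to conclude that
\[
\mu(t+\tau)\sigma\le1+(t+\tau)\big(nK^{1+\frac1n}+2n\mu DK\big)\le C
\]
at this point. Hence $f\le C$ everywhere.
\end{proof}

\section{Non-degeneracy estimate}

From now on $n\geq3$. The goal of this section is the lower bound for $R$ in Theorem \ref{thm:nondeg}. By Lemma \ref{lem:speed}, Theorem \ref{thm:sigma} and $1/\beta\le\lambda_n\le R$, we have
\begin{equation}\label{eq:k}
k\le C,\qquad k\beta\le C,\qquad k\le CR .
\end{equation}
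Since $H\geq\lambda_1=K/R^{n-1}$, $t\le T'$ and $n-1\geq2$, we also have
\begin{equation}\label{eq:H}
H\geq\frac{c\,k}{R^2}\qquad\text{wherever } R\le1 .
\end{equation}

The function $R$ is positive and continuous, but it need not be smooth. We show that $\cL R\le0$ in the viscosity sense.

\begin{lemma}[Supersolution]\label{lem:super}
Let $t_1>0$. Suppose that a smooth function $\varphi$ satisfies $\varphi\le R$ near $(p_1,t_1)$ for $t\le t_1$, with equality at $(p_1,t_1)$. Then $\cL\varphi\le0$ at $(p_1,t_1)$.
\end{lemma}

\begin{proof}
Extend a unit eigenvector for $\lambda_1(p_1,t_1)$ to a time-independent vector field $\xi$, by parallel transport along the geodesics of $g(t_1)$ issuing from $p_1$. The smooth function $\lambda=h(\xi,\xi)/g(\xi,\xi)$ satisfies $\lambda\le\lambda_1$. At $(p_1,t_1)$ we have $\lambda=\lambda_1$, $\nabla_l\lambda=h_{11l}$ and $\cL\lambda=\cL h^1_1$. Since
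\[
\sum_{j,l}\frac{h_{1jl}^2}{\lambda_j\lambda_l}\geq\sum_ia_{i1}^2+2\lambda_1\sum_{l\geq2}\frac{a_{1l}^2}{\lambda_l},
\]
equation \eqref{eq:ev4} gives, at this point,
\[
\cL\log\lambda=\frac{\cL h^1_1}{\lambda_1}-\sum_l\frac{a_{1l}^2}{\lambda_l}\geq\frac1{\lambda_1}\Big(\sum_{i\geq2}a_{i1}^2-\kappa_1^2\Big)+\sum_{l\geq2}\frac{a_{1l}^2}{\lambda_l}-H .
\]
Let $f=\log K-\log\lambda$. Then $\nabla_1f=\sum_{i\geq2}a_{i1}$ and $\nabla_lf=\kappa_l-a_{1l}$. Hence
\begin{align*}
\cL f&\le-\frac1{\lambda_1}\sum_{i\geq2}a_{i1}^2-\sum_{l\geq2}\frac{\kappa_l^2+a_{1l}^2}{\lambda_l}\\
&\le-\frac{(\nabla_1f)^2}{(n-1)\lambda_1}-\sum_{l\geq2}\frac{(\nabla_lf)^2}{2\lambda_l}\le-\frac{\|\nabla f\|_b^2}{n-1},
\end{align*}
where the last step uses $n\geq3$. Thus $\hat R=e^{f/(n-1)}$ satisfies $\cL\hat R\le0$ at $(p_1,t_1)$. Since $\varphi\le R\le\hat R$, with equality at $(p_1,t_1)$, we conclude that $\cL\varphi\le\cL\hat R\le0$ there.
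\end{proof}

We now fix a point $X_0\in\Sigma_0\setminus\cS$ and allow the constants to depend on it. Near $X_0$ the hypersurface $\Sigma_0$ has interior tangent balls of a uniform radius, and the nearest point projection onto $\Sigma_0$ is well defined and Lipschitz. After a translation and a dilation $(X,t)\mapsto(aX,a^{n+1}t)$ with $a$ large, we may therefore assume that $X_0=0$ and that the following hold.
\begin{enumerate}
\item[(a)] Every point of $\Sigma_0\cap B_8$ lies in a closed unit ball contained in $E_0$.
\item[(b)] Every $X\in E_0\cap B_4$ has a unique nearest point $\pi(X)\in\Sigma_0$. The outer unit normal $N(X)$ of $\Sigma_0$ at $\pi(X)$ is a $1$-Lipschitz function of $X$.
\end{enumerate}
It follows that every $X\in E_0\cap B_4$ lies in a closed unit ball contained in $E_0$. Indeed, we take the ball centered at $X$ if $|X-\pi(X)|\geq1$, and the tangent ball at $\pi(X)\in B_8$ otherwise.

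Given a unit vector $e$, we define
\[
s=|\nu-e|,\qquad w=u_0(e)-\la F,e\ra+\delta\geq\delta .
\]
By \eqref{eq:ev1} and $s^2=2-2\la\nu,e\ra$,
\begin{equation}\label{eq:sw}
\cL (s^2)=H(2-s^2),\qquad \cL w=(n-1)\la\nu,e\ra\le n .
\end{equation}
The interior balls give the following lower bound for the speed:
\begin{equation}\label{eq:ball}
k+w\geq\tfrac14s^2\qquad\text{wherever } F\in B_4 .
\end{equation}
To see this, let $F\in\overline B_1(P)\subset E_0$. Then $u_0(v)\geq\la P,v\ra+1$ for all unit vectors $v$, and \eqref{eq:lower} gives
\[
k+w\geq2-\la F-P,\nu+e\ra\geq2-|\nu+e|=2-\sqrt{4-s^2}\geq\tfrac14s^2 .
\]

\begin{lemma}[Barrier]\label{lem:barrier}
There is a constant $c>0$, independent of $e$, such that $R\geq cs$ at every point where $F\in B_3$ and $w\le s^2/576$.
\end{lemma}

\begin{proof}
Let $(p_*,t_*)$ be such a point, and put $\phi=|F-F(p_*,t_*)|^2$.

\smallskip

\noindent\textit{Step 1: Barrier construction.} Consider the compact set
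\[
\cD=\{(p,t):\ 0\le t\le t_*,\ \phi\le1,\ w\le s^2/8\}.
\]
By \eqref{eq:ball}, we have $k\geq s^2/8\geq w\geq\delta$ on $\cD$. In particular $t>0$, $s>0$ and $s/\sqrt k\le3$ there. The function
\[
G=s(1-4\phi)+\frac{s^2}{\sqrt k}-12\sqrt w
\]
is smooth near $\cD$ and satisfies $G\le4s$ on $\cD$. It is negative at the points of $\cD$ where $\phi=1$ or $w=s^2/8$, and $G\geq s/2$ at $(p_*,t_*)$. It is therefore enough to bound
\[
m=\max_{\cD}\frac GR>0 .
\]
The rest of the proof takes place at a point where this maximum is attained. There $G>0$, so $\phi<1$ and $w<s^2/8$. Lemma \ref{lem:super}, applied to $G/m$, gives
\begin{equation}\label{eq:LG}
\cL G\le0 .
\end{equation}

\smallskip

\noindent\textit{Step 2: The mean curvature is large.} We have $R\le4s/m$. By \eqref{eq:k}, $s^2\le8k\le CR\le Cs/m$, so $s\le C/m$. If $m$ is large, then $s\le1$, $R\le1$ and $4s\sqrt k\le\frac13$. Now \eqref{eq:H} and $k\geq s^2/8$ give
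\begin{equation}\label{eq:large}
\frac{s\sqrt H}{\sqrt k}\geq cm,\qquad H\geq cm^2\geq1 .
\end{equation}

\smallskip

\noindent\textit{Step 3: The barrier is a subsolution.} Let $e^i=\la e,\nabla_iF\ra$ be the tangential components of $e$. Then
\[
\nabla_is=-\frac{\lambda_ie^i}s,\qquad \nabla_iw=-e^i,\qquad \sum_i(e^i)^2=s^2\Big(1-\frac{s^2}4\Big).
\]
Since $s\le1$ and $|\nabla\phi|\le2$, it follows that
\begin{equation}\label{eq:grad}
\|\nabla s\|_b^2\le H,\qquad \|\nabla w\|_b^2\geq\frac{s^2}{2H},\qquad |\la\nabla s,\nabla\phi\ra_b|\le2 .
\end{equation}
Put $\psi=1-4\phi+2s/\sqrt k$. By the chain rule,
\begin{align*}
\cL G={}&\psi\,\cL s+\frac1{\sqrt k}\Big(2\|\nabla s\|_b^2-\frac{2s}k\la\nabla s,\nabla k\ra_b+\frac{3s^2}{4k^2}\|\nabla k\|_b^2\Big)-\frac{s^2}{2k^{3/2}}\cL k\\
&-4s\,\cL\phi-8\la\nabla s,\nabla\phi\ra_b-12\,\cL\sqrt w .
\end{align*}
The positivity of $G$ implies $s/\sqrt k\le\psi\le7$. So \eqref{eq:sw} and \eqref{eq:grad} give
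\[
\psi\,\cL s=\psi\Big(\frac{H-\|\nabla s\|_b^2}s-\frac{Hs}2\Big)\geq\frac{H-\|\nabla s\|_b^2}{\sqrt k}-4Hs .
\]
Completing the square shows that the quadratic form in $\nabla s$ and $\nabla k$ is at least $\frac23\|\nabla s\|_b^2$. Also $\cL k<0$. Hence the first line in the formula for $\cL G$ is at least
\[
\frac{2H}{3\sqrt k}-4Hs\geq\frac H{3\sqrt k}.
\]

By \eqref{eq:ev3} and \eqref{eq:k}, $\cL\phi\le2\beta+2n\le C/s^2$. So the two terms containing $\phi$ are at least $-C/s$. Finally, by \eqref{eq:sw} and \eqref{eq:grad},
\[
\cL\sqrt w=\frac{\cL w}{2\sqrt w}-\frac{\|\nabla w\|_b^2}{4w^{3/2}}\le\frac1{2\sqrt w}\Big(n-\frac{s^2}{4Hw}\Big).
\]
The right hand side is positive only if $w>s^2/(4nH)$. In all cases, therefore, $\cL\sqrt w\le n^{3/2}\sqrt H/s$.

Adding these estimates and using \eqref{eq:large}, we obtain
\[
\cL G\geq\frac H{3\sqrt k}-\frac{C\sqrt H}s\geq\frac{\sqrt H}s\,(cm-C).
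\]
Together with \eqref{eq:LG}, this shows that $m\le C$.
\end{proof}

Lemma \ref{lem:barrier} applies at points whose distance from $\Sigma_0$ is small compared with $|\nu-N|^2$. For the other points we use a second barrier, whose boundary values are controlled by Lemma \ref{lem:barrier}.

\begin{theorem}[Non-degeneracy]\label{thm:nondeg}
At every point where $F\in B_2$ and $|\nu-N(F)|\geq60\sqrt\delta$, we have
\[
R\geq c\,|\nu-N(F)| .
\]
\end{theorem}

\begin{proof}
Let $(p_*,t_*)$ be such a point. Put $X_*=F(p_*,t_*)$, $Y=\pi(X_*)$, $e=N(X_*)$ and $d=|Y-X_*|$, so that $Y=X_*+de$. Define $s$ and $w$ with this vector $e$, and let $s_*=s(p_*,t_*)$. Note that $w(p_*,t_*)=d+\delta$.

\smallskip

\noindent\textit{Step 1: Reductions.} If $s_*^2\geq576(d+\delta)$, then Lemma \ref{lem:barrier} gives the claim. Otherwise, since $s_*^2\geq3600\,\delta$, we have
\[
d\geq4\delta,\qquad s_*^2\le720\,d,
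\]
and it suffices to prove $R(p_*,t_*)\geq c\sqrt d$.

As $B_d(X_*)\subset E_0$, \eqref{eq:lower} gives $k+\delta\geq d$ at $(p_*,t_*)$. Hence $R(p_*,t_*)\geq cd$ by \eqref{eq:k}. We set $M=10^4$. The last bound settles the case $Md\geq\frac12$, so we assume $Md\le\frac12$.

\smallskip

\noindent\textit{Step 2: Barrier construction.} Let $\eta=\la Y-F,\nu\ra$ and $\phi=|F-X_*|^2$. For $t\le t_*$ we have
\begin{equation}\label{eq:eta}
\eta\le d,\qquad k+\delta\geq\eta+\tfrac12s^2 .
\end{equation}
The first inequality holds because $X_*\in\tilde E_t$. The second follows from \eqref{eq:lower}, because $\overline B_1(Y-e)\subset E_0$ by (a).

On the compact set $\cD=\{0\le t\le t_*,\ \phi\le1,\ s^2\le Md\}$, which contains $(p_*,t_*)$, consider
\[
\Phi=M\Big(\eta-\frac d2\Big)+s^2-1000\,w-2Md\,\phi .
\]
By \eqref{eq:eta},
\begin{equation}\label{eq:Phi}
\Phi\le\tfrac32Md-1000\,w-2Md\,\phi\qquad\text{on }\cD .
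\end{equation}
At $(p_*,t_*)$ we have $\eta=d(1-s_*^2/2)\geq\frac34d$ and $w\le\frac54d$, so $\Phi(p_*,t_*)\geq d$.

Let $(p_1,t_1)$ be a maximum point of $\Phi/R$ on $\cD$. Then
\[
\frac d{R(p_*,t_*)}\le\frac\Phi R(p_1,t_1)\le\frac{2Md}{R(p_1,t_1)} .
\]
So it remains to prove that $R(p_1,t_1)\geq c\sqrt d$.

\smallskip

\noindent\textit{Step 3: The contact point.} At $(p_1,t_1)$ we have $\Phi>0$. By \eqref{eq:Phi}, this gives $\phi<1$ and $w\le Md/576$. By the definition of $\Phi$, it also gives $\eta+s^2/M>d/2$. Hence $k\geq d/4$ by \eqref{eq:eta}, and in particular $t_1>0$.

If $s^2=Md$ at $(p_1,t_1)$, then Lemma \ref{lem:barrier} applies there, and $R\geq cs\geq c\sqrt d$.

If $s^2<Md$, then Lemma \ref{lem:super} gives $\cL\Phi\le0$ at $(p_1,t_1)$. By \eqref{eq:ev2} and \eqref{eq:sw},
\[
\cL\Phi=H(2-s^2-M\eta)-M(n+1)-1000\,\cL w-2Md\,\cL\phi .
\]
Here $s^2+M\eta\le2Md\le1$ and $\cL w\le n$. Moreover $d\,\cL\phi\le8k\beta+2nd\le C$ by \eqref{eq:ev3} and \eqref{eq:k}. It follows that $H\le C$. By \eqref{eq:H}, either $R\geq1\geq\sqrt d$, or $R^2\geq ck/H\geq cd$. This completes the proof.
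\end{proof}

\section{Optimal regularity}

We now pass to the viscosity solution $\Sigma_t$ and prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a sequence of $\delta$-approximations with $\delta\to0$, as in Section 2.

If $\Sigma_0$ is of class $C^{1,1}$, then $E_0=E'+\overline B_\rho$ for some convex body $E'$ and some $\rho>0$. In this case we approximate $E'$ from inside and add $\overline B_\rho$, so that $\lambda_1\le1/\rho$ at $t=0$, and we put $\omega=1$. In the general case we put $\omega=1/t$. In both cases $\omega\geq c$, and Theorem \ref{thm:sigma} gives
\begin{equation}\label{eq:lambda}
\lambda_1=\frac K{R^{n-1}}\le\frac K{\lambda_n}\,R^{2-n}\le\sigma R^{2-n}\le C\omega R^{2-n}.
\end{equation}

\smallskip

\noindent\textit{Step 1: Estimate along curves.} We claim that each $X_0\in E_0\setminus\cS$ is the center of a ball $U$ with the following property. If $\delta$ is small, $0<t\le T'$, and $X,X'$ are joined by a curve of length $\ell$ in $\tilde\Sigma_t\cap U$, then
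\begin{equation}\label{eq:curve}
|\nu(X)-\nu(X')|\le C(\omega\ell)^{\frac1{n-1}}+C\sqrt\delta .
\end{equation}

If $X_0$ is an interior point of $E_0$, we take $U$ compactly contained in the interior of $E_0$. Then \eqref{eq:lower} and \eqref{eq:k} give $R\geq c$ in $U$ for small $\delta$. Hence $\lambda_1\le C\omega$ there. So $|\nu(X)-\nu(X')|\le\min\{C\omega\ell,2\}$, which implies \eqref{eq:curve}.

If $X_0\in\Sigma_0\setminus\cS$, we normalize as in Section 4 and take $U=B_2$. Let
\[
V=\nu-N(F),\qquad V_\delta=\big(|V|-60\sqrt\delta\big)_+\frac V{|V|},
\]
with $V_\delta=0$ where $V=0$. By Theorem \ref{thm:nondeg} and \eqref{eq:lambda}, we have $|V_\delta|^{n-2}\lambda_1\le C\omega$ in $U$. The map $V\mapsto V_\delta$ is $1$-Lipschitz. Along the curve, parametrized by arc length, we therefore have almost everywhere
\[
\big|\big(|V_\delta|^{n-2}V_\delta\big)'\big|\le(n-1)|V_\delta|^{n-2}(\lambda_1+1)\le C\omega .
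\]
We integrate and apply the elementary inequality
\[
|a-b|^{n-1}\le2^{n-2}\big||a|^{n-2}a-|b|^{n-2}b\big|,\qquad a,b\in\rno,
\]
to get $|V_\delta(X)-V_\delta(X')|^{n-1}\le C\omega\ell$. Since $|V-V_\delta|\le60\sqrt\delta$ and $|N(X)-N(X')|\le\min\{\ell,2\}$, this proves \eqref{eq:curve}.

\smallskip

\noindent\textit{Step 2: Passage to the limit.} Since $B_{2r}(O)\subset\tilde E_t\subset B_D(O)$, the radial projection of $\tilde\Sigma_t$ to the unit sphere about $O$ is uniformly bi-Lipschitz. So any two points $X,X'\in\tilde\Sigma_t$ are joined in $\tilde\Sigma_t$ by a curve of length at most $C|X-X'|$. If both points lie in a sufficiently small open ball $U'$ concentric with $U$, then this curve stays in $U$. Thus \eqref{eq:curve} holds on $\tilde\Sigma_t\cap U'$ with $|X-X'|$ in place of $\ell$.

Let $X\in\Sigma_t\cap U'$, and let $\nu$ be any outer unit normal of $E_t$ at $X$. As $\delta\to0$, the point of $\tilde E_t$ nearest to $X+\nu$ converges to $X$, and the normal of $\tilde\Sigma_t$ at that point converges to $\nu$. Therefore
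\[
|\nu-\nu'|^{n-1}\le C\omega\,|X-X'|
\]
for all $X,X'\in\Sigma_t\cap U'$ and all outer unit normals $\nu,\nu'$ at these points. Taking $X=X'$ shows that the normal is unique. Hence $\Sigma_t\cap U'$ is of class $C^{1,\frac1{n-1}}$.

Finally, we cover $E_0\cap Z$, or all of $E_0$ in case (1), by finitely many balls $U'$. For pairs of points whose distance is at least a Lebesgue number of this cover, the estimate is trivial. This proves both parts of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $e$ be the outer unit normal of $\Pi$, and let $w(X)=u_0(e)-\la X,e\ra$, which is nonnegative on $E_0$. For $\epsilon>0$, let $\mu_\epsilon(t)$ be the spherical measure of the compact set $\nu(\Sigma_t\cap\{w\le\epsilon\})$. This quantity is upper semicontinuous under Hausdorff convergence of convex bodies.

For a smooth solution, $\mu_\epsilon(t)$ is the integral of $K$ over $\Sigma_t\cap\{w\le\epsilon\}$, which is the rate at which volume is lost in $\{w\le\epsilon\}$. By approximation and Fatou's lemma, the viscosity solution therefore satisfies
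\begin{equation}\label{eq:volume}
\big|(E_{t_1}\setminus E_{t_2})\cap\{w\le\epsilon\}\big|\le\int_{t_1}^{t_2}\mu_\epsilon(t)\,dt,\qquad 0\le t_1<t_2\le T' .
\end{equation}

Suppose that $\Sigma_t$ is of class $C^{1,\gamma}$. Let $e^\top$ be the tangential part of $e$, and suppose that $\theta=|e^\top(X)|>0$ at some $X\in\Sigma_t$. Along an integral curve of $e^\top/|e^\top|$ starting at $X$, we have $|e^\top|\geq\theta/2$ for a length $c\theta^{1/\gamma}$. Along this arc $w$ decreases by at least $c\theta^{1+1/\gamma}$. Since $w\geq0$, we conclude that $\theta^{1+1/\gamma}\le Cw(X)$. Hence
\begin{equation}\label{eq:mu}
\mu_\epsilon(t)\le C\epsilon^{\frac{n\gamma}{1+\gamma}},
\end{equation}
where $C$ depends only on $n$, $\gamma$ and the H\"older constant of $\nu$.

For $\gamma=\frac1{n-1}$ the exponent in \eqref{eq:mu} equals $1$. So Theorem \ref{thm:main} gives $\mu_\epsilon(t)\le C\epsilon$ uniformly on $[0,T']$. By convexity, $\epsilon^{-1}|E_t\cap\{w\le\epsilon\}|\to\cA(t)$ as $\epsilon\to0$. We divide \eqref{eq:volume} by $\epsilon=1/j$ and apply Fatou's lemma once more to obtain
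\[
0\le\cA(t_1)-\cA(t_2)\le\int_{t_1}^{t_2}q(t)\,dt,\qquad q(t)=\limsup_{j\to\infty}\,j\,\mu_{1/j}(t)\le C .
\]
Thus $\cA$ is Lipschitz on $[0,T']$, for every $T'<T$.

If $\cA(t_2)<\cA(t_1)$, then $q>0$ on a subset of $[t_1,t_2]$ of positive measure. On the other hand, \eqref{eq:mu} shows that $q(t)=0$ whenever $\Sigma_t$ is of class $C^{1,\gamma}$ for some $\gamma>\frac1{n-1}$. This proves the second assertion. The last one holds because $E_t$ shrinks to a point, so that $\cA(t)\to0$ as $t\to T$.
\end{proof}

\end{document}
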